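\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[2]{\medskip\noindent$#1^\circ$. \textit{#2.}}

\title{Approach to Edelman's law, to all orders,\\
for the least singular value of an i.i.d.\ matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We expand the distribution function of the least singular value of a real
$n\times n$ matrix with i.i.d.\ subgaussian entries $\xi$ to all orders in
$1/n$. The entries need not have a density, so sign matrices are included.

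Scaling by $(n+\E\xi^4-7/2)^{1/2}$ gives convergence to Edelman's law at rate
$n^{-2}$, and no centering and scaling does better. The first correction
stays accurate, in relative terms, down to exponentially small values.
Consequently the Spielman--Teng inequality holds whenever $\E\xi^4<7/2$ and
fails whenever $\E\xi^4>7/2$.
\end{abstract}

\section{Introduction}

\citet{Ed} found the limiting distribution of the least singular value of a
square Gaussian matrix, and \citet{TV} showed that it is universal, with an
error $O(n^{-c})$. This article determines the error to all orders. We are
guided by the observation of \citet{JM}, made for the largest eigenvalue of
GOE and GUE, that the leading error can be cancelled by adjusting the
normalizing constants, which doubles the order of convergence. The same turns
out to happen at the hard edge for every subgaussian entry distribution.

Let $\xi$ be real and subgaussian, with mean $0$ and variance $1$, and put
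\[
\kappa=\E\xi^4-3,\qquad \chi=\E\xi^6-15\,\E\xi^4+30 .
\]
Let $M$ be an $n\times n$ matrix of independent copies of $\xi$, let
$\sigma(\cdot)$ denote the least singular value, and for $s\ge0$ set
\[
H_n(s)=\PP\{\sqrt n\,\sigma(M)\le s\},\qquad F(s)=1-e^{-s-s^2/2}.
\]
Here $F$ is Edelman's law. Constants may depend on the law of $\xi$.

\begin{theorem}\label{th1}
There are polynomials $\pi_1,\pi_2,\dots$, depending on the law of $\xi$ and
vanishing at $0$, such that for every $J$
\[
\sup_{s\ge0}\Bigl|H_n(s)-F(s)-e^{-s-s^2/2}\sum_{j=1}^J\frac{\pi_j(s)}{n^j}\Bigr|
\le C_J\,n^{-J-1}.
\]
\end{theorem}

\begin{theorem}\label{th2}
Let $\nu_n=n+\kappa-\frac12$. Uniformly in $s\ge0$,
\[
\PP\{\sqrt{\nu_n}\,\sigma(M)\le s\}=F(s)+n^{-2}e^{-s-s^2/2}R(s)+O(n^{-3}),
\]
where
\[
R(s)=\Bigl(\frac1{16}-\frac{13\kappa}8+2\kappa^2-\frac\chi2\Bigr)(s+s^2)
+\Bigl(\frac1{24}-\frac\kappa4\Bigr)s^3-\frac\kappa8\,s^4 .
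\]
No deterministic centering and scaling of $\sigma(M)$ gives an error
$o(n^{-2})$.
\end{theorem}

\begin{theorem}\label{th3}
There is $c>0$ such that, uniformly in $0\le s\le1$,
\begin{equation}\label{tail}
H_n(s)=F(s)+\frac{2\kappa-1}{4n}\,sF'(s)+O\bigl(s\,n^{-21/20}+e^{-cn}\bigr).
\end{equation}
If $\E\xi^4<7/2$, then for some $c>0$
\begin{equation}\label{ST}
H_n(s)\le s+e^{-cn}\qquad\text{for all }n\ge1,\ s\ge0 .
\end{equation}
If $\E\xi^4>7/2$, then for each $c>0$ the inequality in \eqref{ST} fails at
$s=1/n$ for all large $n$.
\end{theorem}

These results bear on three questions. The first is how fast the limit is
reached. \citet{EGP} computed the $1/n$ term, with remainder $o(1/n)$, for
complex entries that have a Gaussian component. In examples supported by
simulation they wrote the remainder as $O(n^{-2})$, also for uniform and
Bernoulli entries. Theorem~\ref{th2} establishes a remainder of this order for
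real square matrices and identifies it. Table~\ref{tab} lists some cases.

The second is how finely the limit describes a discrete ensemble. For a sign
matrix $H_n$ is a step function, and for sums of lattice variables the
corresponding steps rule out a smooth expansion. Theorem~\ref{th1} shows that
no such obstruction arises here. In particular it gives a local limit theorem
at every polynomial scale: for fixed $A$, uniformly in $s\ge0$ and
$h\ge n^{-A}$,
\[
\PP\{s<\sqrt n\,\sigma(M)\le s+h\}=h\,\{F'(s)+O(h+n^{-1})\}.
\]

The third is which distributions obey \eqref{ST}. \citet{SpT} conjectured
this inequality for signs. \citet{SSS} proved it up to a factor $1+o(1)$ for
all subgaussian laws, and suspected that the factor cannot be removed in that
generality. The conjecture for signs has recently been proved by \citet{HC},
whose upper bound for small $s$ has slope $1-1/(2n)+O(n^{-1.02})$, and with
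the optimal exponential rate by \citet{Gong}. Theorem~\ref{th3} shows that the
true slope for signs is $1-5/(4n)+o(1/n)$. It also confirms the suspicion of
\citet{SSS} and locates the threshold. For example, normalized sparse signs
with $\PP\{\xi\ne0\}=p$ satisfy \eqref{ST} if $p>2/7$ and violate it if
$p<2/7$. The boundary case $\E\xi^4=7/2$ is decided only in part; see the end
of Section~\ref{sec:exp}.

\begin{table}[t]
\centering
\caption{The scaling constant, and the coefficients of $R$, in
Theorem~\ref{th2}}\label{tab}
\smallskip
\begin{tabular}{lcccccc}
\hline
Law of $\xi$&$\kappa$&$\chi$&$\nu_n$&$s+s^2$&$s^3$&$s^4$\\
\hline
signs&$-2$&$16$&$n-5/2$&$53/16$&$13/24$&$1/4$\\
uniform&$-6/5$&$48/7$&$n-17/10$&$4099/2800$&$41/120$&$3/20$\\
Gaussian&$0$&$0$&$n-1/2$&$1/16$&$1/24$&$0$\\
sparse signs, $p=1/4$&$1$&$-14$&$n+1/2$&$119/16$&$-5/24$&$-1/8$\\
\hline
\end{tabular}
\end{table}

\medskip\noindent\textit{Outline of proof.}
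Let $U_m$ be an $n\times m$ matrix whose columns form a uniformly random
orthonormal frame orthogonal to the last $n-m$ columns of $M$. Let $Y_m$ be
$U_m^T$ times the first $m$ columns of $M$, and put
\[
p_m(s)=\PP\{\sqrt m\,\sigma(Y_m)\le s\},\qquad\text{so that }p_n=H_n .
\]
\citet{TV} showed that, when $m$ is a small power of $n$, $Y_m$ is nearly
Gaussian and $p_m$ is close to $p_n$. The difference $p_m-p_n$ is, however,
much larger than $1/n$. We show in Section~\ref{sec:extra} that $p_m$ is a
polynomial in $1/m$ up to any prescribed power of $1/n$, so that this
difference can be cancelled. In Section~\ref{sec:poly} we expand $p_m$ for
small $m$ and then set $m=n$. The first correction is a multiple of $sF'(s)$,
which is why a change of scale removes it. Section~\ref{sec:exp} shows that
$H_n$ is almost linear below the polynomial scales. Discreteness is handled
throughout by Proposition~\ref{diffuse}, which is stated with the other
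preparatory estimates in Section~\ref{sec:rect}.

\medskip\noindent\textit{Related work.}
Hard edge corrections for Laguerre ensembles are due to \citet{Bo},
\citet{PS} and \citet{FT}. Quantitative universality was studied by
\citet{Wang}. The cancellation in Section~\ref{sec:extra} is that of the
generalized jackknife [\citet{SGO}]. We decouple quadratic forms as in
\citet{Go} and \citet{CTV}. Proposition~\ref{diffuse}(a) is essentially the
structure theorem of \citet{RV08,RV09}. Results in the spirit of part (b) were
proved for symmetric matrices by \citet{Ve}, from whom we take the idea of
working on a small set of coordinates, and by \citet{CJMS}.
Section~\ref{sec:exp} follows the plan of \citet{SSS}, which is to expose one
column, truncate a spectral sum and rescale. We carry it out with relative
error $o(1/n)$, where theirs is a negative power of $\log n$.

\section{Rectangular matrix estimates}\label{sec:rect}

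We take $n$ large throughout. A quantity is \emph{negligible} if it is
$O(n^{-D})$ for every $D$. An event holds \emph{with overwhelming probability}
(w.o.p.) if its complement has negligible probability. We write $|\cdot|$ for
the Euclidean or Hilbert--Schmidt norm and $\|\cdot\|$ for the operator norm.
A sufficiently small absolute constant $\delta>0$ is fixed once and for all.

Let $B$ be an $n\times(n-m)$ matrix of independent copies of $\xi$. By
\citet[Theorem~1.1]{RV09}, for all $\eps\ge0$,
\begin{equation}\label{RV}
\PP\{\sigma(B)\le\eps(\sqrt n-\sqrt{n-m-1})\}\le(C\eps)^{m+1}+e^{-cn}.
\end{equation}
For a vector $x$ of independent centered subgaussian variables, the
Hanson--Wright inequality [\citet{RV13}] states that
\begin{equation}\label{HW}
\PP\{|x^TKx-\E x^TKx|>t\}\le2\exp\{-c\min(t^2/|K|^2,\ t/\|K\|)\}.
\end{equation}
It covers bilinear forms as well, by stacking two vectors.

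When $B$ has full rank, let $G=(B^TB)^{-1}$, and let $P$ be the orthogonal
projection onto $\ker B^T$. Put $\hat G=mG$ and $\hat P=(n/m)P$. The leading
$q\times q$ corners satisfy
\begin{equation}\label{schur}
[G]_q=(X^TP'X)^{-1},\qquad [P]_q=(I+X^TG'X)^{-1}.
\end{equation}
In the first formula $X$ consists of the first $q$ columns of $B$, and in the
second $X^T$ consists of the first $q$ rows. A prime refers to the matrix that
remains when these are deleted.

\begin{lemma}\label{geom}
The following hold w.o.p.

\textup{(a)} If $\log^3n\le m\le n/2$, then $\|G\|\le Cn/m^2$, and all entries
of $\hat G-I$ and $\hat P-I$ are $O(m^{-1/2}\log n)$.

\textup{(b)} If $1\le m\le\lceil\log^3n\rceil$, the eigenvalues
$\lambda_1\ge\lambda_2\ge\cdots$ of $G/n$ satisfy $\lambda_j\le Cj^{-2}$ for
$j\ge\log^3n$, and $\lambda_j\ge cj^{-2}$ for $\log^3n\le j\le\sqrt n$.
\end{lemma}

\begin{proof}
The norm bound follows from \eqref{RV}. For $\hat G$, apply \eqref{HW} to
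\eqref{schur} with $q=2$, using $\tr P'=|P'|^2=m+2$. These two facts, applied
to $G'$, give $1+\tr G'=(n/m)\{1+O(m^{-1/2}\log n)\}$ and
$|G'|^2\le\|G'\|\tr G'\le Cn^2/m^3$. Then \eqref{HW} gives the claim for
$\hat P$.

For (b), let $\lambda^{(l)}_j$ be the eigenvalues obtained when only $n-l$
columns are kept. For $l\le l'$, interlacing gives
$\lambda^{(l)}_{j+l'-l}\le\lambda_j^{(l')}\le\lambda_j^{(l)}$. Hence
$\lambda_j\le\lambda_1^{(j)}\le Cj^{-2}$ for $j\le n/2$, and larger $j$ follow
by monotonicity. By (a), $\sum_i\lambda_i^{(l)}\sim1/l$ when $l=o(n)$. Since
$\sum_{i>2l}\lambda_i^{(l)}\le\sum_i\lambda_i^{(3l)}$, we get
$\sum_{i\le2l}\lambda_i^{(l)}\ge1/(2l)$. Take $l$ to be a large constant
multiple of $j$. The first $j$ terms contribute at most $Cj/l^2\le1/(4l)$, so
$\lambda_j\ge\lambda_j^{(l)}\ge1/(8l^2)$.
\end{proof}

We need the moments of $\hat P$ much more precisely. Write $\E_0$ for
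expectation when $\xi$ is Gaussian. Appendix~\ref{app:mom} proves the
following.

\begin{proposition}\label{moments}
Let $m=k\in[n^\delta,n^{2\delta}]$, and let $f$ be a fixed monomial in the
entries of a symmetric matrix.

\textup{(a)} For every $D$ there is a polynomial in $1/k$ and $k/n$, with
constant coefficients, that equals $\E f(\hat P)$ up to $O(n^{-D})$.

\textup{(b)} $\E f(\hat P)=\E_0f(\hat P)+O(n^{-1})$. If some index occurs an
odd number of times in $f$, then $\E f(\hat P)=O(n^{-2})$.

\textup{(c)} $\E\hat P_{11}^2=\E_0\hat P_{11}^2+\kappa/n+O(n^{-1}k^{-1/3})$.
\end{proposition}

The next result takes the place of a smoothness assumption on $\xi$. Let
$\phi_a(t)=\E e^{(a+it)\xi}/\E e^{a\xi}$. Given a constant $c_1>0$, call
$y\in\R^n$ \emph{diffuse} if
\[
\prod_{i\notin J}|\phi_{a_i}(y_i)|\le\exp\{-c_1\min(|y|^2,n)\}
\]
for every set $J$ of at most $c_1n$ indices and all $a_i\in[-1,1]$. The proof
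is in Appendix~\ref{app:arith}.

\begin{proposition}\label{diffuse}
There is $c_1>0$ such that the following hold for $1\le m\le\sqrt n$.

\textup{(a)} With probability at least $1-e^{-cn}$, every $y$ with
$|y|\le e^{c_1n/m}$ and $|B^Ty|\le c_1\min(\sqrt n\,|y|,n)$ is diffuse.

\textup{(b)} Fix $D$, and let $x\in\R^n$ and $\lambda\in[0,1]$ be
deterministic. For $n\ge n_0(D)$, with probability at least $1-e^{-\sqrt n}$,
every $y$ with $|B^Ty|\le|y|\le n^D$ and $(BB^T-\lambda)y\in\R x$ is diffuse.
\end{proposition}

Finally we express $p_m$ through a small quadratic form. Write $M=[X,B]$,
where $X$ has $r$ columns and $B$ has full rank. Let $b_{r+1},\dots,b_n$ be
the columns of $BG$. Then $|b_i|^2$ is a diagonal entry of $G$, and $b_i$ is
orthogonal to every column of $B$ except column $i$ of $M$. For a set
$S\supset\{1,\dots,r\}$ of size $m$, put $w_i=m^{-1}1\{i\in S\}$ and
\begin{equation}\label{TAQ}
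T_w=\sum_{i>r}w_ib_ib_i^T,\qquad A_w=T_w(I-s^2T_w)^{-1}-s^{-2}P,\qquad
Q_w=w_1I+X^TA_wX .
\end{equation}

\begin{lemma}\label{reduce}
Let $S=\{1,\dots,m\}$, $s>0$ and $s^2\|T_w\|<1$. Then
$\sqrt m\,\sigma(Y_m)\le s$ if and only if $\lambda_{\max}(Q_w)\ge0$.
\end{lemma}

\begin{proof}
Consider the quadratic form $|Mz|^2-s^2\sum w_iz_i^2$. Minimizing over the
coordinates outside $S$ shows that it is positive definite exactly when
$\sqrt m\,\sigma(Y_m)>s$. Now let $a$ be the first $r$ coordinates of $z$, and
let $v=(I-P)Mz$, which runs over the range of $B$. Then
$z_i=\langle b_i,v-Xa\rangle$ for $i>r$, and the form equals
\[
|PXa|^2-s^2w_1|a|^2+|v|^2-s^2(v-Xa)^TT_w(v-Xa).
\]
This is strictly convex in $v$, with minimum $-s^2a^TQ_wa$.
\end{proof}

\section{Extrapolation}\label{sec:extra}

\begin{proposition}\label{extra}
For every $D$ there is $d$ with the following property. For each $n$ and each
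$s\in[n^{-D},\log n]$ there is a polynomial $\Pi$ of degree at most $d$ such
that
\[
p_m(s)=\Pi(1/m)+O(n^{-D})\qquad\text{for }m=n\text{ and for }
n^\delta\le m\le n^{2\delta}.
\]
The error is uniform in $s$ and $m$.
\end{proposition}

\begin{proof}
Take $r=\lceil\log^3n\rceil$ in \eqref{TAQ}. Let $S$ consist of
$1,\dots,r$ and $m-r$ further indices, chosen uniformly and independently of
$M$. A star in place of $w$ refers to $m=n$.

\step1{Sampling}
Let $\mathcal E$ be the event that $B$ satisfies the conclusions of
Lemma~\ref{geom}. On $\mathcal E$ we have $|b_i|^2\le2/r$, so
$s^2\tr T_w\le1/2$ for every $S$. By Lemma~\ref{reduce} and exchangeability of
the columns, $p_m(s)$ differs negligibly from
$\PP(\mathcal E\cap\{\lambda_{\max}(Q_w)\ge0\})$.

For $m\le n^{2\delta}$, a sample of $m-r$ indices drawn with replacement has
no repetition with probability at least $1/2$. We may therefore apply a
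variance bound and the bounded differences inequality to such a sample. This
shows that, on $\mathcal E$ and w.o.p.,
\begin{equation}\label{sample}
|T_w-T_*|+|\tr(T_w-T_*)|\le n^{-\delta/3}.
\end{equation}
Let $\mathcal E'$ be the intersection of $\mathcal E$ with \eqref{sample}. On
$\mathcal E'$, Lemma~\ref{geom}(b) shows that $A_w$ has $r^4$ eigenvalues
exceeding $r^{-9}$.

\step2{The characteristic function}
For a symmetric $r\times r$ matrix $\Omega$ let
$\Phi(\Omega)=\E_Xe^{i\tr\Omega Q_w}$. We claim that
\begin{equation}\label{cf}
\E\,1_{\mathcal E'}|\Phi(\Omega)|\le e^{-cr^4}\qquad
\text{for }r^{12}\le|\Omega|\le n^{D+3}.
\end{equation}
Fix a partition of the rows into a bounded number of sets of size at most
$c_1n$. Let $P_0$ project onto the top $r^4$ eigenvectors of $A_w$. One set
$J$ of the partition has $\sum_{i\in J}(P_0)_{ii}\ge cr^4$. Let $\bar X$ be
the difference of two independent copies of $X$, with the rows outside $J$ set
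to zero. Choose a column $\Omega e_a$ of norm at least $|\Omega|/\sqrt r$. We
apply Cauchy--Schwarz in the rows outside $J$ and expand the square. The phase
becomes linear in those rows, and so
\[
|\Phi(\Omega)|^2\le\E_{\bar X}\prod_{i\notin J}|\phi_0(y_i)|,\qquad
y=2|\Omega e_a|\,A_wx,\quad x=\bar X\Omega e_a/|\Omega e_a| .
\]
The entries of $x$ on $J$ are independent and subgaussian, with variance $2$.
By \eqref{HW}, outside probability $e^{-cr^4}$ we have $|x|\le n$ and
$|P_0x|\ge1$. Then $|A_wx|\ge r^{-9}$ and $r^2\le|y|\le n^{3D+5}$. To prove
\eqref{cf} it remains to check that $y$ is diffuse, outside a further
probability $e^{-cr^4}$.

If $m\le n^{2\delta}$, the range of $A_w$ is orthogonal to the $n-m$ columns
outside $S$. Proposition~\ref{diffuse}(a) applies to the matrix of those
columns. If $m=n$, then
\[
A_*=n^{-1}(BB^T-s^2/n)^{-1},\qquad
|B^TA_*|^2\le4n^{-2}\sum_i|b_i|^2\le1/n .
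\]
By \eqref{HW}, $|B^TA_*x|\le r^2n^{-1/2}\le|A_*x|$ outside probability
$e^{-cr^4}$. For each of the boundedly many possible sets $J$, the vector $x$
is independent of $B$. So Proposition~\ref{diffuse}(b) applies, and \eqref{cf}
follows.

\step3{Smoothing}
Let $\Gamma,\Gamma'$ be independent standard Gaussian elements of the
Euclidean space of symmetric $r\times r$ matrices. Let $p$ be the density of
$Q'=Q_w+n^{-D-2}\Gamma'$ given $B$ and $S$. A ball of polynomial radius in
this space has volume $e^{O(r^2\log n)}$. By \eqref{cf} and Markov's
inequality, together with the Gaussian factor for $|\Omega|>n^{D+3}$, we have
w.o.p.
\[
\int_{|\Omega|\ge r^{12}}|\hat p(\Omega)|\,d\Omega\le e^{-r^3}.
\]
Fix $B$ and $S$ for which this and $\mathcal E'$ hold.

Let $\varphi$ be a real Schwartz function on $\R$ with $\hat\varphi=1$ on
$[-1,1]$. Given a symmetric matrix $E$, let $\tilde p$ be the convolution of
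$p$ with $r^{12}\varphi(r^{12}\,\cdot)$ along the direction of $E$. Then
$\|p-\tilde p\|_\infty\le Ce^{-r^3}$. Both functions have negligible $L^1$
norm outside the ball of radius $n^{2D+2}$, so $\|p-\tilde p\|_1$ is
negligible. Writing $\tau_E$ for translation by $E$ and differentiating
$\varphi$, we obtain for fixed $L$
\[
\|(I-\tau_E)^Lp\|_1\le C_L(r^{12}|E|)^L+O(n^{-D}).
\]
Take $E=h\Gamma$ with $h=n^{-\delta/10}$, take $L$ large, and average over
$\Gamma$. With
\[
\Xi(Q)=\sum_{j=1}^L(-1)^{j-1}\binom Lj\PP\{\lambda_{\max}(Q+jh\Gamma)\ge0\},
\]
this gives $\PP\{\lambda_{\max}(Q')\ge t\}=\E\,\Xi(Q'-tI)+O(n^{-D})$ for every
$t$. The $j$th derivatives of $\Xi$ in unit directions are $O(h^{-j})$, and
$|Q'-Q_w|\le n^{-D-1}$ w.o.p. We use $t=\pm n^{-D-1}$ to remove the noise, and
then average over $B$ and $S$. The result is
\begin{equation}\label{smooth}
p_m(s)=\E\,1_{\mathcal E}\,\Xi(Q_w)+O(n^{-D}).
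\end{equation}

\step4{Polynomials in the weights}
With $V=(I-s^2T_*)^{-1}$ we have $A_w-A_*=\sum_{j\ge1}A^{(j)}$ on
$\mathcal E'$, where
\[
A^{(j)}=s^{2j-2}V\{(T_w-T_*)V\}^j,\qquad
|A^{(j)}|+|\tr A^{(j)}|\le(Cn^{-\delta/3}\log^2n)^j .
\]
For the trace with $j=1$ we used \eqref{sample} and $|V^2-I|\le C$. Fix $l$
and put
\[
\Delta_w=(w_1-1/n)I+\sum_{j\le l}X^TA^{(j)}X .
\]
By \eqref{HW}, w.o.p.\ $|\Delta_w|\le n^{-\delta/4}$ and
$|Q_w-Q_*-\Delta_w|\le n^{-l\delta/4}$. For $l$ large we may therefore replace
$\Xi(Q_w)$ in \eqref{smooth} by the Taylor polynomial of order $l$ of $\Xi$ at
$Q_*$, evaluated at the increment $\Delta_w$. The exceptional events do not
matter, because this polynomial has polynomially bounded second moment on
$\mathcal E$.

The Taylor polynomial is a polynomial in $w$ of degree at most $d=l^2$. Its
coefficients depend on $M$ and $s$, but not on $m$ or $S$. A monomial of
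degree $j$ in $w$ that involves $q\le j$ distinct indices above $r$ has mean
\[
m^{-j}\prod_{i=0}^{q-1}\frac{m-r-i}{n-r-i}.
\]
This is a polynomial in $1/m$ of degree at most $j$, which completes the
proof.
\end{proof}

We use the proposition through the following \emph{substitution rule}. Let
$n^{-D}\le s\le\log n$. Suppose that, for a fixed $d'$ and numbers
$a_i=a_i(n,s)$,
\[
p_k(s)=\sum_{|i|\le d'}a_ik^{-i}+O(n^{-D})\qquad
\text{for }n^\delta\le k\le n^{2\delta}.
\]
Then
\begin{equation}\label{rule}
H_n(s)=\sum_{0\le i\le d'}a_in^{-i}+O(n^{-D}).
\end{equation}
To see this, assume $d'\ge d$ and put $k_0=\lceil n^\delta\rceil$. The Laurent
polynomial $\sum a_ik^{-i}-\Pi(1/k)$ is $O(n^{-D})$ at $k=jk_0$ for
$1\le j\le2d'+1$. Inverting a fixed Vandermonde matrix shows that each of its
terms is $O(n^{-D})$ at $k=k_0$. The terms with $i\ge0$ are no larger at
$k=n$.

\section{Polynomial scales}\label{sec:poly}

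We now prove Theorems~\ref{th1} and~\ref{th2}. In this section
$n^\delta\le k\le n^{2\delta}$, $U=U_k$ and $Y=Y_k$.

\step1{The Gaussian case}
Let $\gamma_\Sigma$ be the density of a $k\times k$ matrix with independent
$N(0,\Sigma)$ rows, and let $\gamma=\gamma_I$. Let $\bar F_k(s;\Sigma)$ be the
$\gamma_\Sigma$-measure of $\mathcal A=\{y:\sqrt k\,\sigma(y)>s\}$. With $g$
standard normal and $v=s^2/g^2$,
\begin{equation}\label{gauss}
\bar F_k(s;\Sigma)=\exp\Bigl(-\frac{s^2}{2k}\tr\Sigma^{-1}\Bigr)\,
\E\det\Bigl(I+\frac vk\Sigma^{-1}\Bigr)^{-1/2}.
\end{equation}
Indeed, $W=y^Ty$ has density proportional to
$(\det\Sigma)^{-k/2}(\det W)^{-1/2}e^{-\tr\Sigma^{-1}W/2}$. Put $x=s^2/k$ and
substitute $W=xI+\Sigma^{1/2}V\Sigma^{1/2}$. Apart from the first factor in
\eqref{gauss} and a constant depending only on $k$, this leaves
\[
\int_{V>0}\det(x\Sigma^{-1}+V)^{-1/2}e^{-\tr V/2}\,dV\ \propto\
\int_{\R^k}e^{-xz^T\Sigma^{-1}z/2}(1+|z|^2)^{-(k+1)/2}\,dz .
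\]
Here we wrote the determinant as a Gaussian integral in $z$ and integrated out
$V$. The last weight is proportional to the density of a standard Gaussian
vector divided by $g$. The constant is fixed by taking $s=0$, and
\eqref{gauss} follows.

Put $q=v/(k+v)$. By \eqref{gauss}, any fixed derivative of $\bar F_k$ in the
entries of $\Sigma$, at $\Sigma=I$, is the mean of $e^{-s^2/2}(1+v/k)^{-k/2}$
times a fixed polynomial in $x$ and $q$. The function $q^j(1+v/k)^{-k/2}$ has
an expansion in $1/k$, uniform in $v\ge0$, whose coefficients are polynomials
times $e^{-v/2}$. This follows from Taylor's formula for $v\le k^{1/4}$, while
for larger $v$ both sides are negligible. Differentiating the identity
$\E e^{-tv/2}=e^{-s\sqrt t}$ shows that $\mu_j=e^s\,\E v^je^{-v/2}$ is a
polynomial in $s$, with
\begin{equation}\label{mu}
\mu_1=s,\quad\mu_2=s+s^2,\quad\mu_3=3\mu_2+s^3,\quad\mu_4=15\mu_2+6s^3+s^4.
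\end{equation}
Thus \emph{every fixed derivative of $\bar F_k$ at $\Sigma=I$ has an expansion
in $1/k$, uniform in $s$, whose coefficients are polynomials times
$e^{-s-s^2/2}$.} Also $|\partial_s\bar F_k(s;I)|\le C$, since
$\E\min(v,1)\le Cs$.

\step2{Edgeworth expansion}
Condition on $U$ and on the last $n-k$ columns of $M$, and assume that these
satisfy Lemma~\ref{geom}(a) and Proposition~\ref{diffuse}(a). For complex
$k\times k$ matrices write $\langle Z,Z'\rangle=\tr Z^TZ'$, and set
$\Lambda(Z)=e^{-\langle Z,Z\rangle/2}\,\E e^{\langle Z,Y\rangle}$. The rows of
$U$ have norm $O(\sqrt{k/n})$. Let $\kappa_j$ be the cumulants of $\xi$. For
$|Z|\le2k^2$,
\[
\Lambda(Z)=\exp\sum_{j\ge3}\Psi_j(Z),\qquad
\Psi_j(Z)=\frac{\kappa_j}{j!}\sum_{i,a}(UZ)_{ia}^j,
\]
and $|\Psi_j(Z)|\le(Ck^7n^{-1/2})^{j-2}\le n^{-0.45(j-2)}$. Give $\Psi_j$ the
weight $j-2$. Let $\mathcal P$ be the sum of the terms of total weight at most
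$3D$ in the expansion of the exponential.

Let $\eta=n^{-D-1}$, and let $p$ be the density of $Y+\eta\Gamma$, where
$\Gamma$ is independent with density $\gamma$. Fourier inversion after
exponential tilting gives
\[
\frac{p(y)}{\gamma(y)}=\int\Lambda(y+i\theta)\,
e^{\eta^2\langle y+i\theta,y+i\theta\rangle/2}\,\gamma(\theta)\,d\theta .
\]
For $|y|\le k^2$ the integrand has modulus at most
\[
Ce^{-\eta^2|\theta|^2/2}\prod_{i,a}\bigl|\phi_{(Uy)_{ia}}((U\theta)_{ia})\bigr|.
\]
The columns of $U\theta$ are diffuse when $|\theta|\le n^{D+2}$, and beyond
that range the Gaussian factor suffices. So the region $|\theta|>k^2$
contributes at most $n^{Ck^2}e^{-ck^4}$. On the remaining region we replace
$\Lambda$ by $\mathcal P$. The Hermite identity
$\gamma(y)\int\mathcal P(y+i\theta)\gamma(\theta)\,d\theta
=\mathcal P(-\nabla)\gamma(y)$ then yields
\[
p=\mathcal P(-\nabla)\gamma+O(n^{-D})\,\gamma\quad\text{and}\quad p\le2\gamma
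\qquad\text{on }|y|\le k^2 .
\]
Both $p$ and $\mathcal P(-\nabla)\gamma$ have negligible $L^1$ norm outside
this ball. The noise changes $\sqrt k\,\sigma(Y)$ by at most $n^{-D}$ w.o.p.,
and $\bar F_k$ is Lipschitz in $s$. Averaging over $U$, we obtain
\begin{equation}\label{edge}
1-p_k(s)=\int_{\mathcal A}(\E\mathcal P)(-\nabla)\gamma+O(n^{-D}).
\end{equation}

\step3{Proof of Theorem~\ref{th1}}
The law of $U$ is unchanged by right multiplication with a Haar orthogonal
matrix $O$. By the Weingarten formula [\citet{CS}],
$\E\prod_l\langle u_l,Oz_l\rangle$ vanishes for an odd number of factors.
For an even number it is a sum, over pairs of pairings, of a product of inner
products of the $u_l$, a product of inner products of the $z_l$, and a
rational function of $k$.

Apply this to a term $\Psi_{j_1}\cdots\Psi_{j_l}$ of $\mathcal P$. We obtain
monomials of degree $e=\frac12\sum j_i$ in $P=UU^T$, multiplied by monomials
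in $Z^TZ$. The rows are exchangeable. So the sum over row labels with a given
pattern of $l'\le l$ distinct values equals
\begin{equation}\label{count}
n(n-1)\cdots(n-l'+1)\,(k/n)^e\,\E f(\hat P)
\end{equation}
for a monomial $f$. Since $l'\le e$, Proposition~\ref{moments}(a) approximates
this to any order by a polynomial in $k$, $1/k$ and $1/n$.

Under $Z\mapsto-\nabla$, the entry $(Z^TZ)_{ab}$ becomes
$\nabla_a\cdot\nabla_b$, where $\nabla_a$ acts on column $a$. Moreover
\begin{equation}\label{heat}
\nabla_a\cdot\nabla_b\,\gamma_\Sigma
=(1+\delta_{ab})\,\partial\gamma_\Sigma/\partial\Sigma_{ab}.
\end{equation}
The sum over column labels therefore produces derivatives of $\bar F_k$,
multiplied by polynomials in $k$. By step $1^\circ$, $1-p_k(s)$ equals
$e^{-s-s^2/2}$ times a fixed polynomial in $k$, $1/k$, $1/n$ and $s$, up to
$O(n^{-D})$.

Rule \eqref{rule} now shows that $1-H_n(s)$ is $e^{-s-s^2/2}$ times a
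polynomial in $1/n$ and $s$, up to $O(n^{-D})$, for $n^{-D}\le s\le\log n$.
Monotonicity extends this to $s>\log n$. The bound $H_n(s)\le Cs+e^{-cn}$,
from \eqref{RV}, extends it to $s<n^{-D}$ and shows that the corrections
vanish at $0$. The coefficient of $n^{-j}$ does not depend on $D>j$, by
uniqueness of asymptotic expansions. The leading coefficient is $1$, as
\eqref{final} below confirms. This proves Theorem~\ref{th1}.

\step4{The terms up to order $n^{-2}$}
Terms of weight at least $5$ contribute $O(n^{-2.25})$ to \eqref{edge}, and
terms of odd weight have mean zero. Write $z_a$ for the columns of $Z$. When
$\xi$ is Gaussian, $U$ is a uniform frame. Hence Proposition~\ref{moments}(b)
allows us to treat distinct rows of $\sqrt n\,U$ as independent standard
Gaussian vectors, with an error $O(k^C/n)$ in each moment. In any term of
\eqref{count} with $l'-e\le-2$, this costs $O(k^Cn^{-3})$ in \eqref{edge}.
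Here $C$ is absolute, so the cost is $O(n^{-2-c})$ for small $\delta$.

Among the terms of weight $4$, those with a factor $\Psi_3$ drop out. The other
two give
\[
\E\Psi_6\approx\frac{15\kappa_6}{720\,n^2}\sum_a|z_a|^6,\qquad
\tfrac12\E\Psi_4^2\approx\frac12\Bigl(\frac\kappa{8n}\sum_a|z_a|^4\Bigr)^2 .
\]
The terms of weight $2$ are $\Psi_3^2/2$ and $\Psi_4$. In $\Psi_3^2/2$,
distinct row labels contribute $O(k^Cn^{-3})$, by the second part of
Proposition~\ref{moments}(b). Distinct column labels contribute nothing,
because $\mathcal A$ is invariant under changing the sign of a column. What
remains is $15\kappa_3^2(72n^2)^{-1}\sum_a|z_a|^6$. Finally
$\E_0P_{11}^2=k(k+2)/\{n(n+2)\}$, so Proposition~\ref{moments}(c) gives
\[
\E\Psi_4=\frac\kappa8\,\frac{n\,\E P_{11}^2}{k(k+2)}\sum_a|z_a|^4
=\frac\kappa{8n}\Bigl\{1+\frac{\kappa-2}n+O(n^{-1-c})\Bigr\}\sum_a|z_a|^4 .
\]
Let $\partial_a=\partial/\partial\Sigma_{aa}$, and note that
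$\kappa_6+10\kappa_3^2=\chi$. Using \eqref{heat}, and the bound
$\sum_a\partial_a^2\bar F_k=O(1)$ which follows from the next step, we find
\begin{equation}\label{second}
1-p_k(s)=\Bigl\{1+\alpha\sum_a\partial_a^2+\beta\sum_a\partial_a^3
+\frac{\alpha^2}2\Bigl(\sum_a\partial_a^2\Bigr)^2\Bigr\}\bar F_k(s;I)
+O(n^{-2-c}),
\end{equation}
where
\[
\alpha=\frac\kappa{2n}\Bigl(1+\frac{\kappa-2}n\Bigr),\qquad
\beta=\frac\chi{6n^2}.
\]

\step5{Proof of Theorem~\ref{th2}}
For $\Sigma=\operatorname{diag}(t_a)$, formula \eqref{gauss} reads
$\bar F_k=\E\prod_a\omega(t_a)$, where
$\omega(t)=e^{-x/(2t)}\{1+v/(kt)\}^{-1/2}$. At $t=1$ we have
$\omega''/\omega=-(x+q)+(x+q)^2/4+q^2/2$. With $u=(s^2+v)/2$, the expansions
in $1/k$ begin
\begin{gather*}
k\log\omega=-u+\frac{v^2}{4k}-\frac{v^3}{6k^2}+\cdots,\qquad
\frac{k\omega''}\omega=-2u+\frac{u^2+\frac32v^2}k+\cdots,\\
\frac{k\omega'''}\omega=6u+\cdots,\qquad
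\frac{k\omega''''}\omega=-24u+\cdots .
\end{gather*}
Insert these in \eqref{second} and apply \eqref{rule}. This identifies the
first terms in Theorem~\ref{th1}:
\begin{equation}\label{final}
1-H_n(s)=\E\,e^{-u}\Bigl\{1+\frac{e_1}n+\frac{e_2+e_1^2/2}{n^2}\Bigr\}+O(n^{-3}),
\end{equation}
with
\[
e_1=\frac{v^2}4-\kappa u,\qquad
e_2=-\frac{v^3}6+\frac\kappa2u^2+\frac{3\kappa}4v^2+(\chi-4\kappa^2+2\kappa)u .
\]
By \eqref{mu}, the $1/n$ term of $H_n$ is $(2\kappa-1)sF'(s)/(4n)$.

Now put $a=\kappa-\frac12$. Replacing $\sqrt n$ by $\sqrt{\nu_n}$ multiplies
$u$ and $v$ by $n/(n+a)$. This changes $e_1$ and $e_2$ into
\[
\tilde e_1=v^2/4-u/2,\qquad\tilde e_2=e_2+a(u-v^2)/2 .
\]
Write $\langle f\rangle=e^{s+s^2/2}\,\E e^{-u}f$. From \eqref{mu},
\[
\langle u\rangle=\frac{\mu_2}2,\qquad
\langle u^2\rangle=\frac{\mu_2+2s^3+s^4}4,\qquad
\langle\tilde e_1\rangle=0,\qquad
\frac{\langle\tilde e_1^2\rangle}2=\frac{5\mu_2}{16}+\frac{s^3}8 .
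\]
So the $1/n$ term cancels, and collecting the rest gives
$\langle\tilde e_2+\tilde e_1^2/2\rangle=-R(s)$.

Any other normalization with limit $F$ replaces $s$ by $(1+a_n)s+b_n$, where
$a_n,b_n\to0$. At fixed $s>0$ the error is then
\[
e^{-s-s^2/2}\{(1+s)(a_ns+b_n)+n^{-2}R(s)\}+o(|a_n|+|b_n|+n^{-2}).
\]
For every $\kappa$, the polynomial $R$ has degree at least $3$. Hence $1+s$,
$s(1+s)$ and $R$ are linearly independent, and the error cannot be
$o(n^{-2})$ for all $s$. \qed

\section{Exponential scales}\label{sec:exp}

To prove Theorem~\ref{th3} we show that there is a number $\rho_n=O(n^7)$ such
that
\begin{equation}\label{linear}
H_n(s)=\rho_ns\{1+O(n^{-21/20})\}+O(sn^{-3}+e^{-cn}),\qquad0\le s\le n^{-20}.
\end{equation}
Put $c_0=c_1/4$. By monotonicity we may assume $s\ge e^{-c_0n/2}$.

Take $r=1$ and $m=n$ in Lemma~\ref{reduce}. Discarding probability $e^{-cn}$,
we assume that $B$ has full rank and satisfies Proposition~\ref{diffuse}(a).
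Let $u_0$ be a unit vector in $\ker B^T$, and put $Z=\langle u_0,X\rangle$.
Let $u_j$ be orthonormal eigenvectors of $T_*$ for its nonzero eigenvalues
$\lambda_1\ge\lambda_2\ge\cdots$, which are those of $G/n$. If
$s^2\lambda_1\le1/2$, the event $\sqrt n\,\sigma(M)\le s$ is
\begin{equation}\label{event}
|Z|\le s\sqrt{Q_s},\qquad
Q_s=\frac1n+\sum_{j\ge1}\frac{\lambda_j\langle u_j,X\rangle^2}{1-s^2\lambda_j}.
\end{equation}

\step1{A weighted small ball bound}
Let $f\ge0$ be a polynomial of bounded degree with polynomially bounded
coefficients. Then
\begin{equation}\label{wsb}
\E_X\bigl[f(X)1\{|Z|\le t\}\bigr]\le Ct\,(n\,\E_Xf+e^{-c_0n}),\qquad
t\ge e^{-c_0n}.
\end{equation}
Indeed, majorize the indicator by a nonnegative function whose Fourier
transform is supported in $[-1/t,1/t]$. The left side is then at most
$Ct\int_{|\theta|\le1/t}|\E fe^{i\theta Z}|\,d\theta$. For $|\theta|\le n$ we
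bound the integrand by $\E f$. For larger $|\theta|$ we expand $f$ in
monomials. Each involves boundedly many coordinates, and $\theta u_0$ is
diffuse, so the integrand is at most $n^Ce^{-c_1n}$.

\step2{Atypical matrices $B$}
We have $|X|^2\le2n$ outside probability $e^{-cn}$. By \eqref{event} and
\eqref{wsb},
\[
\PP_X\{\sqrt n\,\sigma(M)\le s\}\le Csn^2(1+\sqrt{\lambda_1})+e^{-cn},
\]
and this is trivially true if $s^2\lambda_1>1/2$. By \eqref{RV},
$\PP\{\sqrt{\lambda_1}>x\}\le Cx^{-2}+e^{-cn}$. We cap the conditional bound
at $1$ and integrate. The matrices with $\lambda_1>n^{10}$ then contribute
$O(sn^{-3}+e^{-cn})$ to $H_n(s)$. The same holds for those with
$\lambda_1\le n^{10}$ that violate Lemma~\ref{geom}(b). From now on we fix a
matrix $B$ of neither kind. In particular $Q_s=Q_0\{1+O(n^{-30})\}$.

\step3{Truncation and noise}
Let $l=\lceil n^{0.8}\rceil$, $l_1=\lceil n^{0.01}\rceil$ and $W=n^{1.09}$.
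Put $z=(\sqrt{\lambda_j}\langle u_j,X\rangle)_{1\le j\le l}$ and
$q_0=1/n+\sum_{j>l}\lambda_j\le1$, and define
\[
f_1=Q_0-|z|^2-q_0,\qquad f_2=\sum_{1\le j\le l_1}(\langle u_j,X\rangle^2-1).
\]
By \eqref{HW} and Lemma~\ref{geom}(b), every fixed $L^p$ norm of $f_1$ is
$O(n^{-1.2})$, and that of $f_2$ is $O(l_1^{1/2})$.

Let $\zeta_0,\dots,\zeta_l$ be independent, with a common even Schwartz
density whose Fourier transform is supported in $[-1,1]$. With
$\zeta=(\zeta_1,\dots,\zeta_l)$, put
\[
Z'=Z+e^{-c_0n}\zeta_0,\qquad z'=z+\zeta/W,\qquad Q'=|z'|^2+q_0 .
\]
Outside probability $e^{-cn}$ we have $|X|^2\le2n$ and
$|Z'-Z|\le se^{-c_0n/4}$. Within the event $|Z|\le sn^7$, and outside a
further probability $O(sn^{-3})$, we also have
\[
|f_1|\le n^{-1.1},\qquad|f_2|\le l_1/2,\qquad
|\langle z,\zeta\rangle|\le n^{0.01}|z|,\qquad|\zeta|^2\le n .
\]
For the first two bounds, apply \eqref{wsb} to high even powers of $f_1$ and
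$f_2$. The last two hold w.o.p.\ given $X$, so \eqref{wsb} with $f=1$
suffices.

These bounds give $Q_0\ge|z|^2\ge\lambda_{l_1}l_1/2\ge cn^{-0.01}$, and hence
$|Q'-Q_0|\le n^{-1.07}Q_0$. Define
\[
\psi(t)=\PP_{X,\zeta_0,\zeta}\{|Z'|\le t\sqrt{Q'},\ |z'|\le n^6\}.
\]
Apart from the exponentially unlikely events above, both \eqref{event} and the
event defining $\psi(t)$ with $t\le2s$ force $|Z|\le sn^7$. So, with
$\eps=n^{-21/20}$ and up to additive errors $O(sn^{-3}+e^{-cn})$,
\begin{equation}\label{sandwich}
\psi((1-\eps)s)\le\PP_X\{\sqrt n\,\sigma(M)\le s\}\le\psi((1+\eps)s).
\end{equation}

\step4{Linearity}
Let $p(t,z)$ be the density of $(Z',z')$. Its Fourier transform at
$(\theta,\omega)$ vanishes unless $|\theta|\le e^{c_0n}$ and
$\max|\omega_j|\le W$. In that range it is bounded by $\prod_i|\phi_0(y_i)|$,
where
\[
y=\theta u_0+\sum_{j=1}^l\omega_j\sqrt{\lambda_j}\,u_j,\qquad
|B^Ty|^2=\frac{|\omega|^2}n\le2n^{1.98}.
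\]
If $|\theta|\ge n$, then $y$ is diffuse and the bound is $e^{-c_1n}$.

Let $\tilde p$ be the convolution of $p$, in $t$, with $n\varphi(n\,\cdot)$,
where $\varphi$ is as in Section~\ref{sec:extra}. Since $(2W)^l=e^{o(n)}$,
\[
\|p-\tilde p\|_\infty\le e^{-c_0n},\qquad
\int\sup_t|\partial_t^j\tilde p(t,z)|\,dz\le Cn^{j+1}\quad(j=0,1).
\]
The region defining $\psi(t)$ has volume at most $e^{o(n)}$. On it we replace
$p$ by $\tilde p(0,z)$. For $t\le2n^{-20}$ this gives
\[
\psi(t)=t\rho(B)+O(t^2n^{14}+e^{-cn}),\qquad
\rho(B)=2\int_{|z|\le n^6}\sqrt{|z|^2+q_0}\;\tilde p(0,z)\,dz .
\]
The number $\rho(B)$ is $O(n^7)$ and does not depend on $s$. Averaging
\eqref{sandwich} over the retained matrices $B$ proves \eqref{linear}.

\step5{Proof of Theorem~\ref{th3}}
For $s\ge n^{-20}$, formula \eqref{tail} follows from Theorem~\ref{th1} with
$J=22$, because $\pi_j(0)=0$. Comparing with \eqref{linear} at $s=n^{-20}$
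gives $\rho_n=1+(2\kappa-1)/(4n)+O(n^{-21/20})$. This proves \eqref{tail} for
smaller $s$ too.

We have $F'(s)=(1+s)e^{-s-s^2/2}\le1$, and $F'$ is bounded below by a positive
constant on $[0,1]$. If $\kappa<1/2$, then \eqref{tail} gives \eqref{ST} for
large $n$. For each of the remaining $n$, the matrix $M$ is invertible with
positive probability, so $\sup_s\{H_n(s)-s\}<1$. Decreasing $c$ covers these
cases. If $\kappa>1/2$, then $F(s)=s+O(s^3)$ gives
$H_n(1/n)-1/n\sim(2\kappa-1)/(4n^2)$. \qed

\medskip
When $\E\xi^4=7/2$ we have $\nu_n=n$ and $R'(0)=11-\E\xi^6/2$.
Theorems~\ref{th1} and~\ref{th2}, at $s=n^{-2}$, then show that \eqref{ST}
fails if $\E\xi^6<22$. We have not decided the case $\E\xi^6\ge22$. Proving
\eqref{ST} there by this method would require \eqref{linear} with relative
error $o(n^{-2})$.

\appendix
\section{Proof of Proposition \ref{diffuse}}\label{app:arith}

Let $\xi'$ be an independent copy of $\xi$. Choose $K$ so that the event
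$\mathcal K=\{|\xi|,|\xi'|\le K,\ |\xi-\xi'|\ge1\}$ has positive probability,
and put
\[
\varrho(t)=\E\bigl[1_{\mathcal K}\{1-\cos t(\xi-\xi')\}\bigr].
\]
Expanding $|\phi_a|^2$ shows that $|\phi_a(t)|\le e^{-c\varrho(t)}$ for
$|a|\le1$. Also $\varrho\le2$, $\varrho(t)\ge ct^2$ for small $t$, and
$\varrho(jt)\le j^2\varrho(t)$ for integers $j$. We write the vector in the
proposition as $\theta y$ with $|y|=1$, and set
$N_{\cI}(\theta)=\sum_{i\in\cI}\varrho(\theta y_i)$. The subscript is omitted
when the sum is over all indices.

We use three standard facts. First, by \citet[Section~2]{RV09}, the following
holds outside probability $e^{-cn}$: $\|B\|\le C\sqrt n$, and every unit $y$
with $|B^Ty|\le c\sqrt n$ has at least $cn$ coordinates of modulus between
$c/\sqrt n$ and $C/\sqrt n$. We work on this event. For such $y$ and a
suitable $c_2>0$,
\begin{equation}\label{spread}
N_{J^c}(\theta)\ge c_2\theta^2\qquad
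\text{if }0\le\theta\le c_2\sqrt n\text{ and }|J|\le c_2n .
\end{equation}
Second, Esseen's inequality gives
\begin{equation}\label{esseen}
\mathcal L_{\cI}(t):=\sup_b\PP\Bigl\{\Bigl|\sum_{i\in\cI}\xi_iy_i-b\Bigr|\le t\Bigr\}
\le Ct\int_0^{1/t}e^{-cN_{\cI}(\theta)}\,d\theta .
\end{equation}
Third, if $l$ independent variables satisfy $\PP\{|\zeta_j|\le t\}\le at$ for
all $t\ge t_0$, then $\PP\{\sum\zeta_j^2\le t_0^2l\}\le(Cat_0)^l$. This is the
tensorization lemma [\citet[Lemma~2.2]{RV08}].

Let $\eps>0$ be a small constant. The constants $C$ below do not depend on it.
Let $\theta_*$ be the least $\theta\ge c_2\sqrt n$ with $N(\theta)\le\eps^2n$.
Deleting $\eps^2n/4$ coordinates lowers $N$ by at most $\eps^2n/2$. In view of
\eqref{spread}, it therefore suffices to show that $\theta_*$ exceeds the norm
of the vector in question.

If $\theta_*$ is finite, the definition of $\varrho$ provides an integer
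$\vartheta$, comparable to $\theta_*$, and a point $p\in\Z^n$ with
$|\vartheta y-p|\le C\eps\sqrt n$. For given $\vartheta$ there are at most
$(C\vartheta/\sqrt n)^n$ such points. Two unit vectors with the same
$(\vartheta,p)$ are within distance
\[
t_0=C\eps\sqrt n/\vartheta
\]
of each other. Note that $1/t_0\le\theta_*$, and that
$N(\theta)\ge\min(c_2\theta^2,\eps^2n)$ on $[0,\theta_*]$.

\medskip\noindent\textit{Part} (a).
We must exclude $\theta_*\le e^{c_1n/m}$ together with
$|B^Ty|\le\eps n/\theta_*$. If $c_1$ is small in terms of $\eps$, then
\eqref{esseen} gives $\mathcal L(t)\le Ct$ for $t\ge t_0$. For each
$(\vartheta,p)$, fix one unit vector $y^0$ that has this property and
satisfies $|\vartheta y^0-p|\le C\eps\sqrt n$, if there is any. The choice does
not depend on $B$. An offending $y$ forces $|B^Ty^0|\le Ct_0\sqrt n$, which has
probability at most $(Ct_0)^{n-m}$. The union bound is
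\[
\sum_{\vartheta\le Ce^{c_1n/m}}(C\eps)^n\,t_0^{-m},
\]
and this is at most $e^{-n}$ for small $\eps$.

\medskip\noindent\textit{Part} (b).
Now $|B^Ty|\le1$, and we must exclude $\theta_*\le n^D$. We may decrease
$\eps$. By the proof of (a) we may assume $\theta_*\ge cn$, so that
$t_0\le Cn^{-1/2}$. Put $\mu=n^{-1/4}$. By \eqref{RV} and interlacing, outside
probability $e^{-c\mu n}$ the matrix $B$ has at most $\mu n$ singular values
below $1$.

Choose a set $\cI$ of rows by including each independently with probability
$\mu$. With positive probability,
\[
|\cI|\le2\mu n,\qquad|y_{\cI}|^2\le4\mu,\qquad
N_{\cI}(\theta)\ge\mu N(\theta)/3\quad\text{on }[n^{1/4},\theta_*].
\]
The last property follows from Chernoff's bound on a grid of mesh $n^{-2}$,
because $\mu N(\theta)\ge cn^{1/4}$ on this interval. Fix such a set. The
inequality $\varrho(jt)\le j^2\varrho(t)$ gives
$N_{\cI}(\theta)\ge c\mu\theta^2$ on $[0,n^{1/4}]$ as well. From
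\eqref{esseen} and \eqref{spread},
\begin{equation}\label{two}
\mathcal L_{\cI}(t)\le Ct/\sqrt\mu\quad(t\ge t_0),\qquad
\mathcal L_{\cI^c}(t)\le Ct\quad(t\ge\sqrt\mu).
\end{equation}
For each triple $(\vartheta,p,\cI)$, fix as before a deterministic
representative $y^0$ that satisfies \eqref{two} and $|y^0_{\cI}|^2\le4\mu$.

Let $B_1$ consist of the rows of $B$ in $\cI$, and $B_2$ of the others. By
interlacing, $B_2^TB_2$ has at most $3\mu n$ eigenvalues below $1$. Let
$\mathcal W_0$ be the span of their eigenvectors. There is a matrix $L$,
determined by $B_2$, such that $\|L\|\le1$ and $LB_2$ is the orthogonal
projection onto $\mathcal W_0^\perp$. The hypothesis on $y$ gives
$B_2B^Ty-\lambda y_{\cI^c}\in\R x_{\cI^c}$. Applying $L$, we get
\[
B^Ty-\lambda Ly_{\cI^c}\in\mathcal W:=\mathcal W_0+\R Lx_{\cI^c}.
\]
This vector has norm at most $2$. The ball of radius $2$ in $\mathcal W$ has a
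$t_0$-net of size $n^{O(\mu n)}=e^{o(n)}$, determined by $B_2$. An offending
$y$ therefore forces both
\[
|B_2^Ty^0_{\cI^c}|\le C\sqrt{\mu n}\qquad\text{and}\qquad
|B_1^Ty^0_{\cI}-b|\le Ct_0\sqrt n,
\]
where $b$ is one of $e^{o(n)}$ vectors determined by $B_2$ and $y^0$.

The first event depends only on $B_2$, and we estimate the second
conditionally on $B_2$. By \eqref{two} and tensorization, their joint
probability is at most
\[
e^{o(n)}(C\sqrt\mu)^{n-m}(Ct_0/\sqrt\mu)^{n-m}\le(Ct_0)^n .
\]
Summing over $\cI$, $p$ and $\vartheta\le Cn^D$ gives $(C\eps)^n$, which is at
most $e^{-n}$ for small $\eps$. \qed

\section{Proof of Proposition \ref{moments}}\label{app:mom}

Put $\eta=k^{-1/3}$. Expectations are restricted to the events of
Lemma~\ref{geom}(a), and negligible errors are ignored. By \eqref{schur}, with
$W=X^TKX$,
\[
[\hat G]_q=W^{-1}\quad\text{for }K=P'/k,\qquad\qquad
[\hat P]_q=\Bigl(\frac knI+W\Bigr)^{-1}\quad\text{for }K=\frac knG' .
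\]
In both cases $K$ is independent of $X$, the entries of $nK-I$ are $O(\eta)$,
and $W=I+O(\eta)$ w.o.p. Up to $O(n^{-D})$ we may thus replace each inverse by
a Taylor polynomial of fixed degree.

Given $K$, expand a moment of order $j$ of the entries of $W$ by the
moment--cumulant formula for the entries of $X$. Each term is a product of
cumulants of $\xi$ and a sum
\begin{equation}\label{graph}
\sum_{i_1,\dots,i_v}\ \prod_{\{a,b\}}K_{i_ai_b},
\end{equation}
where the product runs over the edges of a multigraph. The multigraph has $j$
edges and $v$ vertices, one vertex for each cumulant. Every degree is at least
$2$, so $v\le j$. We have $v\le j-1$ unless all degrees equal $2$, and the
graphs with all degrees equal to $2$ give the value for Gaussian $X$. The sum
\eqref{graph} is $O(n^{v-j})$. By exchangeability, its mean is $n^{v-j}$ times
a combination of moments of $nK$, with coefficients polynomial in $1/k$ and
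$k/n$.

\medskip\noindent\textit{Part} (a).
The preceding paragraph expresses moments of $\hat P$ through moments of
$\hat G'$. For moments of $\hat G$ we have in addition $K^2=K/k$ and
$\tr K=1+q/k$. These identities remove all vertices of degree $2$. What is
left is either the empty graph or a graph with $v\le j-1$. So a moment of
$\hat G$ is a polynomial in $1/k$, plus $1/n$ times a combination of moments
of $\hat P'$. Each round of the two substitutions gains a factor $1/n$, and
$D$ rounds suffice. The parameters $n$ and $k$ move by bounded amounts, and
these shifts are re-expanded in $1/k$ and $k/n$.

\medskip\noindent\textit{Part} (b).
The joint cumulants of the entries of $W$ are given by the connected graphs. A
connected graph with $v\ge2$ has an edge between distinct vertices, which
gains a factor $O(\eta)$ in \eqref{graph}. Hence all cumulants of order at
least $2$ are $O(\eta)$. They differ from their values for Gaussian $X$ by
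$O(\eta/n)$, with one exception. The graph with $v=1$ and $j=2$ adds
$\kappa\sum_iK_{ii}^2=\kappa/n+O(\eta/n)$ to the variance of each $W_{aa}$.
Let $W^0$ be the version of $W$ with Gaussian $X$ and the same $K$. For any
polynomial $g$ of bounded degree with bounded coefficients, we conclude that
\begin{equation}\label{swap}
\E_Xg(W)-\E_Xg(W^0)=\frac\kappa{2n}\sum_a
\frac{\partial^2g}{\partial W_{aa}^2}(I)+O(\eta/n).
\end{equation}

When $K=P'/k$, the law of $W^0$ does not depend on $P'$. So \eqref{swap}
evaluates $\E-\E_0$ on moments of $\hat G$, and shows that the difference is
$O(1/n)$. For $\hat P$, we apply \eqref{swap} and then this result for
$\hat G'$.

Now suppose that an index occurs an odd number of times in $f$. The Taylor
polynomial is then odd in the corresponding column of $X$. So every graph has a
vertex of odd degree, and $v\le j-1$. The terms of \eqref{graph} with a
repeated label total $O(n^{-2})$. The others give $O(1/n)$ times a moment of
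$\hat G'$ in which some index occurs an odd number of times. That moment
vanishes for Gaussian entries, and so it is $O(1/n)$.

\medskip\noindent\textit{Part} (c).
Since $\E\hat P_{11}=1$, we may consider $(\hat P_{11}-1)^2$ instead. Let
$g(W)$ be its Taylor polynomial. By \eqref{swap}, replacing $W$ by $W^0$
accounts for $\kappa/n+O(\eta/n)$. It remains to show that $\E-\E_0$, applied
to $\E_Xg(W^0)$, is $O(\eta/n)$.

The quantity $\E_Xg(W^0)$ equals $g(\tr K)$ plus terms containing a factor
$\tr K^j$ with $j\ge2$. Expand it in monomials of $\hat G'$ and use
exchangeability. On each monomial $\E-\E_0$ is $O(1/n)$, so we may alter the
coefficients by $O(\eta)$. In particular, we may drop the terms with repeated
labels and replace the normalizing factors by $1$. Two kinds of terms remain:
products containing an off-diagonal entry of $\hat G'$, and products
$\prod_{a\le j}(\hat G'_{aa}-1)$ with $j\ge2$. Both vanish on every matrix
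that differs from $I$ in just one diagonal entry. So when \eqref{swap} is
applied to $\hat G'$, its main term is zero. \qed

\begin{thebibliography}{99}\small
\bibitem[Bornemann(2016)]{Bo}
Bornemann, F. (2016). A note on the expansion of the smallest eigenvalue
distribution of the LUE at the hard edge. \textit{Ann. Appl. Probab.}
\textbf{26} 1942--1946.

\bibitem[Campos et al.(2024)]{CJMS}
Campos, M., Jenssen, M., Michelen, M. and Sahasrabudhe, J. (2024). The least
singular value of a random symmetric matrix. \textit{Forum Math. Pi}
\textbf{12} e3.

\bibitem[Collins and \'Sniady(2006)]{CS}
Collins, B. and \'Sniady, P. (2006). Integration with respect to the Haar
measure on unitary, orthogonal and symplectic group. \textit{Comm. Math.
Phys.} \textbf{264} 773--795.

\bibitem[Costello, Tao and Vu(2006)]{CTV}
Costello, K., Tao, T. and Vu, V. (2006). Random symmetric matrices are almost
surely nonsingular. \textit{Duke Math. J.} \textbf{135} 395--413.

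\bibitem[Edelman(1988)]{Ed}
Edelman, A. (1988). Eigenvalues and condition numbers of random matrices.
\textit{SIAM J. Matrix Anal. Appl.} \textbf{9} 543--560.

\bibitem[Edelman, Guionnet and P\'ech\'e(2016)]{EGP}
Edelman, A., Guionnet, A. and P\'ech\'e, S. (2016). Beyond universality in
random matrix theory. \textit{Ann. Appl. Probab.} \textbf{26} 1659--1697.

\bibitem[Forrester and Trinh(2019)]{FT}
Forrester, P. J. and Trinh, A. K. (2019). Finite size corrections at the hard
edge for the Laguerre $\beta$ ensemble. arXiv:1903.08823.

\bibitem[Gong(2026)]{Gong}
Gong, S. (2026). The Spielman--Teng bound with the optimal exponential rate.
arXiv:2612.05941.

\bibitem[G\"otze(1979)]{Go}
G\"otze, F. (1979). Asymptotic expansions for bivariate von Mises functionals.
\textit{Z. Wahrsch. Verw. Gebiete} \textbf{50} 333--355.

\bibitem[He and Cheng(2026)]{HC}
He, H. and Cheng, G. (2026). The smallest singular value of a random sign
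matrix: the Spielman--Teng conjecture. arXiv:2611.32090.

\bibitem[Johnstone and Ma(2012)]{JM}
Johnstone, I. M. and Ma, Z. (2012). Fast approach to the Tracy--Widom law at
the edge of GOE and GUE. \textit{Ann. Appl. Probab.} \textbf{22} 1962--1988.

\bibitem[Perret and Schehr(2016)]{PS}
Perret, A. and Schehr, G. (2016). Finite $N$ corrections to the limiting
distribution of the smallest eigenvalue of Wishart complex matrices.
\textit{Random Matrices Theory Appl.} \textbf{5} 1650001.

\bibitem[Rudelson and Vershynin(2008)]{RV08}
Rudelson, M. and Vershynin, R. (2008). The Littlewood--Offord problem and
invertibility of random matrices. \textit{Adv. Math.} \textbf{218} 600--633.

\bibitem[Rudelson and Vershynin(2009)]{RV09}
Rudelson, M. and Vershynin, R. (2009). Smallest singular value of a random
rectangular matrix. \textit{Comm. Pure Appl. Math.} \textbf{62} 1707--1739.

\bibitem[Rudelson and Vershynin(2013)]{RV13}
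Rudelson, M. and Vershynin, R. (2013). Hanson--Wright inequality and
sub-gaussian concentration. \textit{Electron. Commun. Probab.} \textbf{18}
no.~82.

\bibitem[Sah, Sahasrabudhe and Sawhney(2024)]{SSS}
Sah, A., Sahasrabudhe, J. and Sawhney, M. (2024). On the Spielman--Teng
conjecture. arXiv:2405.20308.

\bibitem[Schucany, Gray and Owen(1971)]{SGO}
Schucany, W. R., Gray, H. L. and Owen, D. B. (1971). On bias reduction in
estimation. \textit{J. Amer. Statist. Assoc.} \textbf{66} 524--533.

\bibitem[Spielman and Teng(2002)]{SpT}
Spielman, D. A. and Teng, S.-H. (2002). Smoothed analysis of algorithms. In
\textit{Proc. International Congress of Mathematicians}, Vol.~I, 597--606.

\bibitem[Tao and Vu(2010)]{TV}
Tao, T. and Vu, V. (2010). Random matrices: the distribution of the smallest
singular values. \textit{Geom. Funct. Anal.} \textbf{20} 260--297.

\bibitem[Vershynin(2014)]{Ve}
Vershynin, R. (2014). Invertibility of symmetric random matrices.
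\textit{Random Structures Algorithms} \textbf{44} 135--182.

\bibitem[Wang(2022)]{Wang}
Wang, H. (2022). Optimal smoothed analysis and quantitative universality for
the smallest singular value of random matrices. arXiv:2211.03975.
\end{thebibliography}
\end{document}
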